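\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Weyl laws for conformal spectra]
{Weyl laws for conformal spectra, thin cylinders and transplantation
to the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a Weyl law for the conformal spectrum of every closed
  manifold of dimension $n\geq 3$: the supremum of the $k$-th
  normalized Laplace eigenvalue in a conformal class is asymptotic to
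  $a_nk^{2/n}$, where $a_n$ depends only on the dimension. We prove the
  corresponding law for the infimum of the $k$-th positive eigenvalue
  of the conformal Laplacian, which answers a recent question, and for
  the GJMS and Dirac operators. A third Weyl law shows that the energy
  of the harmonic maps produced by eigenvalue optimization becomes
  equidistributed. The proofs adapt the cutting and transplantation
  argument used by A.~Girouard for degenerating tori.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected manifold of dimension $n\geq 3$. For a
Riemannian metric $g$ on $M$, write $dg$ for the Riemannian measure and
$$0=\lambda_0(g)<\lambda_1(g)\leq\lambda_2(g)\leq\cdots$$
for the eigenvalues of the nonnegative Laplacian $\Delta_g$, counted
with multiplicity. By Weyl's law,
$$\lambda_k(g)\Vol(M,g)^{2/n}\sim w_nk^{2/n},
\qquad w_n=4\pi^2|B^n|^{-2/n},$$
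where $B^n$ is the unit ball. The convergence is not uniform in $g$.
This paper describes the asymptotics when the metric is optimized
separately for each $k$.

\subsection{The conformal spectrum}
\begin{definition}
  The \emph{conformal spectrum} of a conformal class $\cC$ on $M$ is
  the sequence
  $$\nu_k(\cC)=\sup_{g\in\cC}\lambda_k(g)\Vol(M,g)^{2/n},
  \qquad k\geq 0.$$
  For the class of the round sphere we write $\nu_k(S^n)$.
\end{definition}
Korevaar~\cite{Kor} proved that
\begin{gather}\label{korevaar}
  \nu_k(\cC)\leq c(\cC)\,k^{2/n}.
\end{gather}
Colbois and El Soufi~\cite{CE1}, who introduced the conformal spectrum,
proved that $\nu_k(\cC)\geq\nu_k(S^n)\geq\nu_1(S^n)k^{2/n}$.
Hassannezhad~\cite{Has} bounded the upper limit of
$\nu_k(\cC)k^{-2/n}$ by a constant depending only on $n$. These results
confine the ratio between two different constants. In dimension two,
the whole conformal spectrum is known for the sphere~\cite{KNPP} and for
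the projective plane~\cite{Kar}. No such formula is available in
dimension $n\geq 3$.\\

\noindent
\textbf{Question}. Does $\nu_k(\cC)k^{-2/n}$ converge? If so, does the
limit depend on the manifold or on the conformal class?\\

The limit exists, and it depends on neither.
\begin{theorem}\label{thmLaplace}
  Let $\cC$ be a conformal class on $M$.
  \begin{itemize}
  \item[a)] There is a constant $B=B(\cC)$ such that for all $k\geq 1$,
    $$\nu_k(S^n)\leq\nu_k(\cC)\leq\nu_k(S^n)+Bk^{\frac{4}{3n}}.$$
    If $\cC$ is locally conformally flat, the exponent $\frac{4}{3n}$
    can be replaced by $\frac1n$.
  \item[b)] With $a_n=\sup_{j\geq 1}\nu_j(S^n)j^{-2/n}$,
    $$\lim_{k\to\infty}\frac{\nu_k(\cC)}{k^{2/n}}=a_n.$$
  \end{itemize}
\end{theorem}
Let $N(g,V)$ be the number of negative eigenvalues of $\Delta_g-V$.
Grigor'yan, Nadirashvili and Sire~\cite{GNS} bounded this number from
below in terms of $\int_M V\,dg$, with a constant depending on the
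conformal class. We obtain the optimal leading coefficient.
\begin{corollary}\label{corGNS}
  For $g\in\cC$, $V\in C^\infty(M)$ and $N=N(g,V)$,
  $$\int_MV\,dg\leq
  \Bigl(a_nN^{\frac2n}+BN^{\frac{4}{3n}}\Bigr)\Vol(M,g)^{1-\frac2n}.$$
  In no conformal class can $a_n$ be replaced by a smaller number.
\end{corollary}
Both statements are proved in section~\ref{secLaplace}.

\subsection{Conformally covariant operators}
For the conformal Laplacian
$Y_g=\Delta_g+\frac{n-2}{4(n-1)}\mathrm{Scal}_g$, the natural problem is
to minimize the positive eigenvalues in a conformal class. This gives
the higher Yamabe invariants of Ammann and Humbert~\cite{AH}. The recent
preprint~\cite{W} asks whether they satisfy a Weyl law with the constant
of the round sphere. It proves an alternative: either this law holds, or
one is in a second case, related to the existence of infinitely many
extremal metrics. We show that the law always holds, and for a larger
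class of operators.

Fix a metric $g_0$. Let $P$ be a formally self-adjoint differential
operator of order $r$, with $1\leq r<n$, on a Hermitian bundle $E$ of
rank $d$ over $M$. Let $P_0=p(D)$, $D=-i\nabla$, be an operator on
$\R^n$ whose symbol $p(\xi)$ is a Hermitian $d\times d$ matrix of
homogeneous polynomials of degree $r$. We assume that $p(\xi)$ is
invertible for $\xi\neq0$ and has a positive eigenvalue for some $\xi$.
\begin{definition}
  The operator $P$ is \emph{modelled on $P_0$} if for each $x\in M$
  there are linear isometries $T_x^*M\to\R^n$ and $E_x\to\mathbb{C}^d$
  which carry its principal symbol $\sigma_P(x,\cdot)$ to $p$.
\end{definition}
For a smooth function $U>0$, let
$\lambda_1^+(U)\leq\lambda_2^+(U)\leq\cdots$ be the positive eigenvalues
of the problem $P\psi=\lambda U\psi$, and define
$$\mu_k(P)=\inf_U\lambda_k^+(U)\Bigl(\int_MU^{n/r}dg_0\Bigr)^{r/n}.$$
The main examples are the conformal Laplacian, the GJMS operators of
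order less than $n$, and the Dirac operator (see~\cite{Mar}). They are
modelled on the Euclidean Laplacian, its powers, and the Euclidean Dirac
operator. By conformal covariance, $\lambda_k^+(U)$ is then the $k$-th
positive eigenvalue for the metric $g=U^{2/r}g_0$, and $\mu_k(P)$ is the
infimum of $\lambda_k^+\Vol^{r/n}$ over the class $[g_0]$.

For a compact self-adjoint operator $H$ and $t>0$, let $n_+(t,H)$ be the
number of eigenvalues greater than $t$. Let $L(P_0)$ be the least
constant such that
\begin{gather}\label{defL}
  n_+\bigl(1,U^{1/2}P_0^{-1}U^{1/2}\bigr)\leq
  L(P_0)\int_{\R^n}U^{n/r}dx
\end{gather}
for all bounded $U\geq0$ with compact support. It is positive by the
assumption on $p$, and finite by a theorem of Cwikel~\cite{Cw}. For the
Laplacian it is, by the Birman--Schwinger principle, the optimal
constant $L_n$ in the Cwikel--Lieb--Rozenblum inequality on $\R^n$.
\begin{theorem}\label{thmCovariant}
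  If $P$ is modelled on $P_0$, then
  $$\lim_{k\to\infty}\frac{\mu_k(P)}{k^{r/n}}=L(P_0)^{-r/n}.$$
  In particular, for the conformal Laplacian the limit is $L_n^{-2/n}$
  in every conformal class, as on the round sphere.
\end{theorem}
The number of nonpositive eigenvalues of $Y_g$ is a conformal invariant,
so including them in the numbering does not change the limit. For this
operator we also estimate the remainder.
\begin{theorem}\label{thmCLR}
  There is a constant $B=B(\cC)$ with the following property. If
  $g\in\cC$, $V\geq0$ is bounded and $X=\int_MV^{n/2}dg$, then the
  number of negative eigenvalues of $Y_g-V$ is at most
  $$L_nX+B(1+X)^{1-\frac{2}{3n}}.$$
\end{theorem}
By Theorem~\ref{thmCovariant}, the coefficient $L_n$ is optimal on every
manifold. The two theorems are proved in section~\ref{secCovariant}.

\subsection{Optimal densities and harmonic maps}
Now fix the metric $g$. For a smooth density $\rho>0$, let
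$\lambda_k(g,\rho)$, $k\geq0$, be the eigenvalues of
$\Delta_gu=\lambda\rho u$, and set
$$\kappa_k(g)=\sup_\rho\lambda_k(g,\rho)\int_M\rho\,dg.$$
\begin{theorem}\label{thmDensity}
  There is a constant $b_n>0$, depending only on $n$, such that
  $$\lim_{k\to\infty}\frac{\kappa_k(g)}{k^{2/n}}
  =b_n\Vol(M,g)^{1-\frac2n}.$$
  Moreover, let $\rho_k\geq0$ be smooth, with $N(g,\rho_k)\leq k$ and
  $\int_M\rho_k\,dg\sim\kappa_k(g)$. Then the measures
  $\rho_k\,dg/\kappa_k(g)$ converge weakly to $dg/\Vol(M,g)$.
\end{theorem}
The proof is in section~\ref{secDensity}. Extending work of Karpukhin
and Stern~\cite{KS} on $k=1$, Vinokurov~\cite{Vin} proved that for
$3\leq n\leq6$ and each $k\geq1$ the supremum is realized by the energy
density of a smooth harmonic map $\Phi_k$ into a unit sphere. That is,
$N(g,|d\Phi_k|^2)\leq k$ and $\int_M|d\Phi_k|^2dg=\kappa_k(g)$.
\begin{corollary}
  For every metric $g$ on $M$, with $3\leq n\leq6$, the measures
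  $k^{-2/n}|d\Phi_k|^2dg$ converge weakly to $b_n\Vol(M,g)^{-2/n}dg$.
\end{corollary}
These statements are analogous to the Weyl law for the volume spectrum,
due to Liokumovich, Marques and Neves~\cite{LMN}, and to the generic
equidistribution of minimal hypersurfaces~\cite{MNS}. No genericity is
needed here.

\subsection{Cutting and transplantation}
Girouard~\cite{Gir} proved that the first conformal eigenvalue of a
degenerating torus tends to that of the sphere. We use his scheme with
the conformal class fixed and the index $k$ as the large parameter.\\

\noindent
\textbf{Girouard's approach.}
The part of the torus which carries most of the area is mapped
conformally to the sphere, and Hersch's renormalization produces test
functions there. These are cut off on cylinders of small area, whose
position is selected by a mean value argument. The cost of the cut-off
is estimated by conformal invariance, so it does not depend on the
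unknown conformal factor.\\

We cut $M$ into many almost conformally flat pieces, along spherical
shells selected by a mean value argument. The cost is controlled by the
conformally invariant $n$-energy of the cut-off. The difficulty is that
the conformal factor is arbitrary, so that cutting the metric may create
many small eigenvalues. We therefore cut a potential and leave the
metric unchanged near the cut. The transplanted object is a
Schr\"odinger operator on the sphere, and Lemma~\ref{lemRenorm} turns it
back into a Laplacian. This lemma takes the place of Hersch's.

Several other ingredients are borrowed. Superadditivity and Fekete's
lemma were applied to extremal eigenvalues of Euclidean domains
in~\cite{CE2}. Potentials of variable sign are central in~\cite{GNS},
where the idea behind Lemma~\ref{lemRenorm}\,b) appears. The
normalization in part a) is that of Karpukhin and M\'etras~\cite{KM}.
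The comparison with cubes in section~\ref{secDensity} is modelled
on~\cite{LMN}.

\subsection{The constants}
We do not compute $a_n$, $b_n$ or $L(P_0)$, and we do not claim that the
exponents in the remainders are optimal. The classical Weyl law and
Lemma~\ref{lemRenorm} give $w_n\leq b_n\leq a_n$.
\begin{remark}
  In every dimension, $a_n>w_n$. Indeed, on the round sphere the
  eigenvalue $l(l+n-1)$ first occurs at the index
  $$k=\frac{2}{n!}\Bigl(l+\frac{n-2}{2}\Bigr)\,l(l+1)\cdots(l+n-2)
  \leq\frac{2}{n!}\Bigl(l+\frac{n-2}{2}\Bigr)^n.$$
  For large $l$ we have $l(l+n-1)>(l+\frac{n-2}{2})^2$, while
  $w_n^{n/2}=\frac{n!}{2}\Vol(S^n)$.
\end{remark}

\section{Analytic background}
Throughout, $c$ denotes positive constants which depend only on
$(M,g_0)$ and on the operator considered. They may change from line to
line.

\subsection{Index of quadratic forms}
The index of a quadratic form $Q$ is the supremum of the dimensions of
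the subspaces on which it is negative definite. A form of finite index
$j$ is nonnegative on a subspace of codimension $j$. Consequently, if
$T_i$ are linear maps and $Q(u)\geq\sum_iQ_i(T_iu)$ on a subspace of
codimension $e$, then
\begin{gather}\label{indexsum}
  \ind Q\leq e+\sum_i\ind Q_i.
\end{gather}
For a Riemannian manifold $(\Omega,g)$, let $N(\Omega,g,V)$ be the index
of $\int_\Omega(|\nabla u|^2-Vu^2)\,dg$ on $C_c^\infty(\Omega)$. For
disjoint open sets $\Omega_i\subset M$,
\begin{gather}\label{bracketing}
  \sum_iN(\Omega_i,g,V)\leq N(g,V).
\end{gather}
Let $\alpha\in C_c^\infty(\Omega)$ and $u\in C^\infty(\Omega)$. Since
$$|\nabla(u\sin\alpha)|^2+|\nabla(u\cos\alpha)|^2
=|\nabla u|^2+u^2|\nabla\alpha|^2,$$
the compactly supported function $v=u\sin\alpha$ satisfies
\begin{gather}\label{cutoff}
  \int_\Omega(|\nabla v|^2-Vv^2)\,dg\leq
  \int_{\supp\alpha}\Bigl(|\nabla u|^2
  -\bigl(V\sin^2\alpha-|\nabla\alpha|^2\bigr)u^2\Bigr)dg.
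\end{gather}

\subsection{Cutting along thin cylinders}
A Euclidean spherical shell is conformally a cylinder. The next lemma
cuts $M$ along thin shells which carry little of a given measure.
Distances and gradients refer to $g_0$.
\begin{lemma}\label{lemCut}
  There is $\ell_0>0$ such that for $0<\ell\leq\ell_0$ there are balls
  $B_1,\dots,B_I$ of radius $2\ell$ with the following property. For
  each integer $m\geq1$ and each finite measure $\mu$ on $M$, there are
  an open set $A$ and functions $\chi_i\in C_c^\infty(B_i)$ such that
  \begin{itemize}
  \item[1.] $\mu(A)\leq c\,\mu(M)/m$ and $\Vol(A,g_0)\leq c/m$;
  \item[2.] $\sum_i\chi_i^2=1$ and
    $\sum_i|\nabla\chi_i|^2\leq c\,(m/\ell)^2\,\mathbf{1}_A$;
  \item[3.] at each point at most $c$ of the $\chi_i$ are nonzero, and
    outside $A$ exactly one is.
  \end{itemize}
  For fixed $\ell$ and $m$, only finitely many families $(\chi_i)$ occur
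  as $\mu$ varies.
\end{lemma}
\begin{proof}
  Let $x_1,\dots,x_I$ be a maximal $\ell$-separated set and
  $B_i=B(x_i,2\ell)$. The balls $B(x_i,\ell)$ cover $M$. For $\ell_0$
  small, a comparison of volumes shows that $I\leq c\ell^{-n}$ and that
  each point lies in at most $c$ of the $B_i$.

  Divide the annulus $\ell<\mathrm{dist}(x_i,\cdot)<2\ell$ into $m$
  concentric open shells of width $\ell/m$. One of them, say $A_i$,
  satisfies $\mu(A_i)\leq\mu(B_i)/m$. Its volume is at most $c\ell^n/m$.
  Hence $A=\bigcup_iA_i$ has the first property.

  For each of the $mI$ shells, fix once and for all a smooth function
  with values in $[0,\pi/2]$ which equals $\pi/2$ on the inner side and
  $0$ on the outer side. We require its gradient to be compactly
  supported in the shell and bounded by $2m/\ell$. Let $\beta_i$ be the
  function attached to $A_i$, and put
  $$\chi_i=\sin\beta_i\prod_{j<i}\cos\beta_j.$$
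  At each point some $\beta_j$ equals $\pi/2$, so
  $\sum_i\chi_i^2=1-\prod_j\cos^2\beta_j=1$. Near a point outside $A$,
  each $\beta_j$ is identically $0$ or $\pi/2$. The remaining assertions
  follow from the bounded overlap of the $B_i$.
\end{proof}

\subsection{Conformal renormalization of potentials}
In the next lemma the potential is allowed to change sign.
\begin{lemma}\label{lemRenorm}
  Let $(Z,h)$ be a closed connected manifold of dimension $n\geq3$, and
  let $V\in C^\infty(Z)$ satisfy $N(h,V)\leq j$. Then
  \begin{itemize}
  \item[a)] $\int_ZV\,dh\leq\nu_j([h])\Vol(Z,h)^{1-2/n}$;
  \item[b)] $\int_ZV\,dh\leq\kappa_j(h)$.
  \end{itemize}
\end{lemma}
\begin{proof}
  We may assume that $\int_ZV\,dh>0$. The lowest eigenvalue of
  $\Delta_h-V$ is then negative. For $s>1$, consider the equation
  \begin{gather}\label{logistic}
    \Delta_hf-Vf+f^s=0.
  \end{gather}
  A small multiple of the positive ground state is a subsolution, and a
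  large constant is a supersolution. The method of sub- and
  supersolutions~\cite{KW} gives a smooth solution $f>0$. Integration by
  parts shows that for all $u\in C^\infty(Z)$,
  \begin{gather}\label{groundstate}
    \int_Z\bigl(|\nabla(fu)|^2-V(fu)^2\bigr)dh
    =\int_Z\bigl(f^2|\nabla u|^2-f^{s+1}u^2\bigr)dh.
  \end{gather}
  Thus the form on the right has index at most $j$. Taking $u=1/f$ and
  applying H\"older's inequality,
  \begin{gather}\label{massbound}
    \int_ZV\,dh\leq\int_Zf^{s-1}dh\leq
    \Bigl(\int_Zf^{s+1}dh\Bigr)^{\frac{s-1}{s+1}}
    \Vol(Z,h)^{\frac{2}{s+1}}.
  \end{gather}

  For a), take $s=\frac{n+2}{n-2}$ and $h'=f^{4/(n-2)}h$. The right side
  of~\eqref{groundstate} equals $\int_Z(|\nabla u|_{h'}^2-u^2)\,dh'$.
  Hence $\lambda_j(h')\geq1$, and so
  $$\Bigl(\int_Zf^{s+1}dh\Bigr)^{2/n}=\Vol(Z,h')^{2/n}\leq\nu_j([h]).$$
  Since $\frac{s-1}{s+1}=\frac2n$, the claim follows
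  from~\eqref{massbound}.

  For b), let $F=\max f$. Evaluating~\eqref{logistic} at a maximum point
  gives $F^{s-1}\leq\max V$. Replacing $f^2$ by $F^2$ on the right side
  of~\eqref{groundstate} does not increase the index. Therefore
  $\lambda_j(h,F^{-2}f^{s+1})\geq1$, which gives
  $\int_Zf^{s+1}dh\leq F^2\kappa_j(h)$. By~\eqref{massbound},
  $$\int_ZV\,dh\leq\kappa_j(h)^{\frac{s-1}{s+1}}
  \bigl(\Vol(Z,h)\max V\bigr)^{\frac{2}{s+1}}.$$
  Let $s\to\infty$.
\end{proof}
Part a), applied to $V=\lambda_k(g,\rho)\rho$, also shows that
\begin{gather}\label{kappanu}
  \kappa_k(g)\leq\nu_k([g])\Vol(M,g)^{1-2/n}.
\end{gather}

\section{Weyl law for the conformal spectrum}\label{secLaplace}
This section contains the proof of Theorem~\ref{thmLaplace}. We fix
$g_0\in\cC$.

\subsection{Transplantation}
Let $Z$ be a closed connected $n$-manifold with a conformal class
$\cC'$. Let $g$ be a metric on an open set $\Omega\subset Z$, and let
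$h_1$ be the metric on $\Omega$ which is conformal to $\cC'$ and
satisfies $dh_1=dg$. We call $g$ \emph{$K$-conformal to $\cC'$} if
$|\xi|_g^2\leq K|\xi|_{h_1}^2$ for every covector $\xi$. This property
depends only on the conformal class of $g$.

In normal coordinates on a ball of radius $2\ell\leq2\ell_0$, we have
$(g_0)_{ab}=\delta_{ab}+O(\ell^2)$. On such a ball, each of $g_0$ and
the Euclidean metric is therefore $K$-conformal to the class of the
other, with
\begin{gather}\label{distortion}
  K=1+c\ell^2.
\end{gather}
\begin{lemma}\label{lemTransplant}
  Suppose that $(\Omega,g)$ has finite volume, that $g$ is $K$-conformal
  to $\cC'$, and that $N(\Omega,g,1)\leq j$. Then for each
  $\alpha\in C_c^\infty(\Omega)$,
  $$\int_\Omega\bigl(\sin^2\alpha-|\nabla\alpha|_g^2\bigr)dg
  \leq K\,\nu_j(\cC')\Vol(\Omega,g)^{1-2/n}.$$
\end{lemma}
\begin{proof}
  Choose $h_0\in\cC'$, and $\zeta\in C_c^\infty(\Omega)$ with values in
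  $[0,1]$ and equal to $1$ on $\supp\alpha$. For $t>0$, the metric
  $h=\zeta h_1+t(1-\zeta)h_0$ belongs to $\cC'$ and agrees with $h_1$ on
  $\supp\alpha$. As $t\to0$, its volume tends to
  $\int_\Omega\zeta^{n/2}dg\leq\Vol(\Omega,g)$. Define
  $$W=K^{-1}\bigl(\sin^2\alpha-|\nabla\alpha|_g^2\bigr),$$
  extended by zero to $Z$. For $u\in C^\infty(Z)$ and $v=u\sin\alpha$,
  inequality~\eqref{cutoff} gives
  $$\int_\Omega(|\nabla v|_g^2-v^2)\,dg\leq
  K\int_Z(|\nabla u|_h^2-Wu^2)\,dh.$$
  Hence $N(h,W)\leq j$ by~\eqref{indexsum}. Apply
  Lemma~\ref{lemRenorm}\,a) and let $t\to0$.
\end{proof}

\subsection{Concentration to points}
We first transplant spheres into small balls of $M$. This recovers the
gluing inequality of Colbois and El Soufi~\cite{CE1} in the form that we
need.
\begin{proposition}\label{propGlue}
  If $k_1+\dots+k_z\leq k$, then
  $$\sum_{i=1}^z\nu_{k_i}(S^n)^{n/2}\leq\nu_k(\cC)^{n/2}.$$
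\end{proposition}
\begin{proof}
  Since $\nu_0=0$, we may assume that each $k_i\geq1$. Let $g_i$ be
  metrics conformal to the round one, scaled so that
  $\lambda_{k_i}(g_i)=1$. Put $v=\sum_i\Vol(S^n,g_i)$. It is enough to
  show that $v^{2/n}\leq\nu_k(\cC)$.

  Remove a closed cap of round radius $\delta$ from each sphere. Let
  $(\Omega,g)$ be the disjoint union of what remains, so that
  $N(\Omega,g,1)\leq k$. Choose $\alpha\in C_c^\infty(\Omega)$ equal to
  $\pi/2$ outside the concentric caps of radius $2\delta$, with gradient
  $O(1/\delta)$. Then
  $$\int_\Omega(\sin^2\alpha-|\nabla\alpha|^2)\,dg=v-O(\delta^{n-2}).$$
  Each component of $\Omega$ is conformal to a Euclidean ball of radius
  $\ell$, for any $\ell>0$. Identify these balls with disjoint geodesic
  balls of $(M,g_0)$ by normal coordinates. By~\eqref{distortion} and
  Lemma~\ref{lemTransplant},
  $$v-O(\delta^{n-2})\leq(1+c\ell^2)\,\nu_k(\cC)\,v^{1-2/n}.$$
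  Let $\ell$ and $\delta$ tend to zero.
\end{proof}

\subsection{Transplantation to the sphere}
Let $k\geq1$ and let $g\in\cC$ be scaled so that $\lambda_k(g)=1$. Put
$v=\Vol(M,g)$. The number $\nu_k(\cC)$ is the supremum of $v^{2/n}$ over
such metrics.

Apply Lemma~\ref{lemCut} to the measure $\mu=dg$. The open sets
$$\Omega_i=\{\chi_i^2>1/2\}\subset B_i$$
are disjoint. By~\eqref{bracketing}, the numbers $k_i=N(\Omega_i,g,1)$
satisfy $\sum_ik_i\leq k$. Fix a smooth function $\Theta$ on $[0,1]$
with $\Theta=0$ on $[0,2/3]$ and $\Theta(1)=\pi/2$, and set
$$\alpha_i=\Theta(\chi_i^2)\in C_c^\infty(\Omega_i),
\qquad\alpha=\sum_i\alpha_i.$$
Normal coordinates and stereographic projection identify $\Omega_i$ with
an open subset of $S^n$. There $g$ is $K$-conformal to the round class,
with $K$ as in~\eqref{distortion}. We apply Lemma~\ref{lemTransplant} to
each piece, then H\"older's inequality, and then
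Proposition~\ref{propGlue} for the round class:
\begin{align}\label{sumpieces}
  \int_M\bigl(\sin^2\alpha-|\nabla\alpha|_g^2\bigr)dg
  &\leq K\sum_i\nu_{k_i}(S^n)\Vol(\Omega_i,g)^{1-2/n}\\
  &\leq K\Bigl(\sum_i\nu_{k_i}(S^n)^{n/2}\Bigr)^{2/n}v^{1-2/n}
  \nonumber\\
  &\leq K\,\nu_k(S^n)\,v^{1-2/n}.\nonumber
\end{align}

\subsection{Energy estimate}
The left side of~\eqref{sumpieces} has a lower bound which depends on
$g$ only through its volume.
\begin{lemma}\label{lemEnergy}
  The function $\alpha$ satisfies
  $$\int_M\sin^2\alpha\,dg\geq\Bigl(1-\frac cm\Bigr)v,\qquad
  \int_M|\nabla\alpha|_g^2\,dg\leq\frac{c\,m}{\ell^2}\,v^{1-2/n}.$$
\end{lemma}
\begin{proof}
  Outside $A$ we have $\alpha=\pi/2$ and $\nabla\alpha=0$. Since
  $\Vol(A,g)\leq cv/m$, the first inequality follows. By conformal
  invariance of the $n$-energy,
  $$\int_M|\nabla\alpha|_g^n\,dg=\int_A|\nabla\alpha|_{g_0}^n\,dg_0
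  \leq\frac cm\Bigl(\frac m\ell\Bigr)^n.$$
  H\"older's inequality on $A$ now gives
  $$\int_M|\nabla\alpha|_g^2\,dg\leq
  c\,m^{-2/n}\Bigl(\frac m\ell\Bigr)^2\Bigl(\frac vm\Bigr)^{1-2/n}
  =\frac{c\,m}{\ell^2}\,v^{1-2/n}.$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLaplace}]
  The lower bound in a) is Proposition~\ref{propGlue} with $z=1$. For
  the upper bound, insert Lemma~\ref{lemEnergy} in~\eqref{sumpieces},
  divide by $v^{1-2/n}$ and take the supremum over $g$. For $m$ large,
  $$\Bigl(1-\frac cm\Bigr)\nu_k(\cC)\leq
  K\nu_k(S^n)+\frac{c\,m}{\ell^2}.$$
  In view of~\eqref{korevaar} for the sphere, there is
  $m_0\geq\ell_0^{-2}$ such that for all $m\geq m_0$ and all $k\geq1$,
  $$\nu_k(\cC)\leq\nu_k(S^n)
  +c\Bigl(K-1+\frac1m\Bigr)k^{2/n}+\frac{c\,m}{\ell^2}.$$
  Take $m=\lceil m_0k^{2/(3n)}\rceil$ and $\ell=m^{-1/2}$. Then
  $K-1=c/m$, and both error terms are $O(k^{4/(3n)})$.

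  If $\cC$ is locally conformally flat, fix $\ell$ so small that each
  ball of radius $2\ell$ embeds conformally in $S^n$. Using these
  embeddings in place of normal coordinates gives $K=1$. The choice
  $m=\lceil m_0k^{1/n}\rceil$ then leads to an error $O(k^{1/n})$.

  By Proposition~\ref{propGlue}, the sequence $\nu_k(S^n)^{n/2}$ is
  superadditive. It is $O(k)$ by~\eqref{korevaar}. Fekete's lemma gives
  $\nu_k(S^n)k^{-2/n}\to a_n<\infty$, and b) follows from a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corGNS}]
  Combine Lemma~\ref{lemRenorm}\,a), Theorem~\ref{thmLaplace}\,a) and
  the inequality $\nu_N(S^n)\leq a_nN^{2/n}$. The constant potentials
  $V=\lambda_k(g)$, together with Theorem~\ref{thmLaplace}\,b), show
  that $a_n$ cannot be lowered.
\end{proof}

\section{Weyl law for conformally covariant operators}
\label{secCovariant}
We now prove Theorems~\ref{thmCovariant} and~\ref{thmCLR}. Write $q=n/r$
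and $L=L(P_0)$. Cwikel's theorem~\cite{Cw} gives, for $t>0$ and bounded
compactly supported $U\geq0$ on $\R^n$,
\begin{gather}\label{cwikel}
  n_+\bigl(t,U^{1/2}|D|^{-r}U^{1/2}\bigr)\leq
  c\,t^{-q}\int_{\R^n}U^q\,dx.
\end{gather}

\subsection{The counting function}
Let $G$ be the inverse of $P$ on $(\ker P)^\perp$, extended by zero on
$\ker P$. It is a classical pseudodifferential operator of order $-r$
with principal symbol $\sigma_P^{-1}$. We refer to~\cite{Tay} for the
standard properties of such operators. For a smooth function $U>0$, let
$N_P(U)$ be the number of eigenvalues of $P\psi=\lambda U\psi$ in the
interval $(0,1)$, and set $H_U=U^{1/2}GU^{1/2}$.
\begin{lemma}\label{lemBS}
  We have $0\leq n_+(1,H_U)-N_P(U)\leq\dim\ker P$.
\end{lemma}
\begin{proof}
  Expand $\psi=\sum_jc_j\psi_j$ in eigensections which are orthonormal
  in $L^2(U\,dg_0)$, and put $f=U^{-1/2}P\psi$. Then
  $$\|f\|^2-\langle H_Uf,f\rangle
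  =\int_MU^{-1}|P\psi|^2dg_0-\langle P\psi,\psi\rangle
  =\sum_j(\lambda_j^2-\lambda_j)|c_j|^2.$$
  The form on the right has index $N_P(U)$. As $\psi$ ranges over the
  domain of $P$, the section $f$ ranges over a subspace of $L^2$ of
  codimension $\dim\ker P$.
\end{proof}

\subsection{Transplantation to Euclidean space}
\begin{proposition}\label{propUpper}
  For each $\epsilon>0$ there is $B_\epsilon$ such that for all smooth
  $U>0$,
  $$N_P(U)\leq(L+\epsilon)\int_MU^q\,dg_0+B_\epsilon.$$
\end{proposition}
\begin{proof}
  Fix $0<\eta<1$. Each point of $M$ has a coordinate neighborhood, with
  a unitary trivialization of $E$, in which
  $$\|\sigma_P(x,\xi)^{-1}-p(\xi)^{-1}\|\leq\eta|\xi|^{-r},
  \qquad dx\leq(1+\eta)\,dg_0.$$
  Fix $\ell\leq\ell_0$ so small that each ball $B_i$ of
  Lemma~\ref{lemCut} lies in such a neighborhood. Let
  $T_i:L^2(B_i,E)\to L^2(\R^n,\mathbb{C}^d)$ be the isometry given by
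  the chart, the trivialization and multiplication by $(dg_0/dx)^{1/2}$.
  Fix $m$, and apply Lemma~\ref{lemCut} to $\mu=U^qdg_0$. Set
  $$G_\eta=P_0^{-1}+2\eta|D|^{-r},\qquad
  R=\sum_i\chi_iT_i^*G_\eta T_i\chi_i-G.$$
  Since $r<n$, the symbol of $G_\eta$ is integrable near $\xi=0$, and
  that region contributes a smooth kernel. Thus $R$ is a self-adjoint
  classical pseudodifferential operator of order $-r$. Its principal
  symbol is positive definite, because $\sum_i\chi_i^2=1$ and
  $p^{-1}+2\eta|\xi|^{-r}-\sigma_P^{-1}\geq\eta|\xi|^{-r}$ in each
  chart. By G\aa rding's inequality and Rellich's theorem, $R$ is
  nonnegative on a subspace of finite codimension. Only finitely many
  families $(\chi_i)$ occur, so this codimension has a bound
  $e=e(\eta,m)$ which is independent of $U$.

  Let $U_i$ equal $U$ where $\chi_i\neq0$ and zero elsewhere, regarded
  as a function on $\R^n$. For $f\in L^2(M,E)$, put $f_i=T_i(\chi_if)$.
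  If $U^{1/2}f$ lies in the subspace above, then
  $$\|f\|^2-\langle H_Uf,f\rangle\geq
  \sum_i\Bigl(\|f_i\|^2-
  \langle U_i^{1/2}G_\eta U_i^{1/2}f_i,f_i\rangle\Bigr).$$
  By~\eqref{indexsum} and Lemma~\ref{lemBS},
  $$N_P(U)\leq e+\sum_in_+\bigl(1,U_i^{1/2}G_\eta U_i^{1/2}\bigr).$$
  Recall that
  $n_+(1,H+H')\leq n_+(1-\sqrt\eta,H)+n_+(\sqrt\eta,H')$. Together
  with~\eqref{defL} and~\eqref{cwikel}, this bounds the $i$-th term by
  $$\Bigl(L(1-\sqrt\eta)^{-q}+c\,\eta^{q/2}\Bigr)\int_{\R^n}U_i^q\,dx.$$
  Finally, properties 1 and 3 of Lemma~\ref{lemCut} give
  $$\sum_i\int_{\R^n}U_i^q\,dx\leq
  (1+\eta)\Bigl(1+\frac cm\Bigr)\int_MU^q\,dg_0.$$
  It remains to choose $\eta$ small and $m$ large.
\end{proof}

\subsection{Concentration to points}
\begin{proposition}\label{propLower}
  Let $U_0\geq0$ be bounded with compact support in $\R^n$, and let
  $j=n_+(1,U_0^{1/2}P_0^{-1}U_0^{1/2})$. For each integer $z\geq1$ there
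  is a smooth $U>0$ on $M$ such that
  $$N_P(U)\geq zj-\dim\ker P,\qquad
  \int_MU^q\,dg_0\leq z\int_{\R^n}U_0^q\,dx+1.$$
\end{proposition}
\begin{proof}
  Choose $z$ distinct points of $M$. Around each, take normal
  coordinates and a unitary trivialization in which
  $\sigma_P(0,\cdot)=p$. For small $t>0$, let $U_t(x)=t^{-r}U_0(x/t)$ in
  each of these charts, and $U_t=0$ elsewhere. Then
  $\int_MU_t^q\,dg_0\to z\int_{\R^n} U_0^q\,dx$ as $t\to0$.

  The kernel of $G$ is smooth off the diagonal. In each chart,
  $$G(x,y)=\Gamma(x-y)+
  O\bigl(|x|\,|x-y|^{r-n}+|x-y|^{r-n+1/2}\bigr),$$
  where $\Gamma$ is the kernel of $P_0^{-1}$, homogeneous of degree
  $r-n$. Rescale each chart by $1/t$. The diagonal blocks of
  $U_t^{1/2}GU_t^{1/2}$ then differ from $U_0^{1/2}P_0^{-1}U_0^{1/2}$ by
  kernels of size $O(t^{1/2}|x-y|^{r-n})$ on a fixed compact set. The
  other blocks have kernels of size $O(t^{n-r})$. By the Schur test, the
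  rescaled operator converges in norm to the direct sum of $z$ copies of
  $U_0^{1/2}P_0^{-1}U_0^{1/2}$. Hence
  $n_+(1,U_t^{1/2}GU_t^{1/2})\geq zj$ for small $t$.

  Now approximate $U_t$, boundedly and almost everywhere, by smooth
  positive functions $U$. Since $G$ is compact, $H_U$ converges in norm
  to $U_t^{1/2}GU_t^{1/2}$. Lemma~\ref{lemBS} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCovariant}]
  If $t>\lambda_k^+(U)$, then $N_P(tU)\geq k$. Apply
  Proposition~\ref{propUpper} to $tU$ and take the infimum over $t$ and
  $U$. This gives $k\leq(L+\epsilon)\mu_k(P)^q+B_\epsilon$, so
  $$\liminf_{k\to\infty}\mu_k(P)^q/k\geq1/L.$$
  Conversely, take $U_0$ with $j\geq1$, and apply
  Proposition~\ref{propLower} with $z=\lceil(k+\dim\ker P)/j\rceil$. The
  resulting function satisfies $\lambda_k^+(U)<1$. Therefore
  $$\limsup_{k\to\infty}\mu_k(P)^q/k\leq\frac1j\int_{\R^n}U_0^q\,dx.$$
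  By the definition of $L$, the infimum of the right side over $U_0$ is
  $1/L$.
\end{proof}

\subsection{Remainder for the conformal Laplacian}
\begin{proof}[Proof of Theorem~\ref{thmCLR}]
  If $g=Ug_0$, then replacing $(g,V)$ by $(g_0,UV)$ changes neither $X$
  nor the number $N$ of negative eigenvalues. We may thus assume that
  $g=g_0$. Apply Lemma~\ref{lemCut} to $\mu=V^{n/2}dg_0$. The IMS
  localization identity
  $$\sum_i|\nabla(\chi_iu)|^2=|\nabla u|^2+u^2\sum_i|\nabla\chi_i|^2$$
  gives, with $W=V+c+c\,(m/\ell)^2\mathbf{1}_A$,
  $$\langle(Y_{g_0}-V)u,u\rangle\geq
  \sum_i\int_M\bigl(|\nabla(\chi_iu)|^2-W(\chi_iu)^2\bigr)dg_0.$$
  Pass to normal coordinates on $B_i$ and apply the Euclidean
  Cwikel--Lieb--Rozenblum inequality to the restriction of $W$ to
  $\{\chi_i\neq0\}$. By~\eqref{indexsum},
  \begin{align*}
    N&\leq(1+c\ell^2)L_n\sum_i\int_{\{\chi_i\neq0\}}W^{n/2}dg_0\\
    &\leq(1+c\ell^2)L_n\int_M(V+c)^{n/2}dg_0+c\int_AW^{n/2}dg_0\\
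    &\leq L_nX+c\Bigl(\ell^2X+(1+X)^{1-2/n}
    +\frac Xm+\frac{m^{n-1}}{\ell^n}\Bigr).
  \end{align*}
  Take $m=\lceil\ell_0^{-2}(1+X)^{2/(3n)}\rceil$ and $\ell=m^{-1/2}$.
  Each error term is then at most $c\,(1+X)^{1-2/(3n)}$.
\end{proof}

\section{Weyl law for optimal densities}\label{secDensity}
It remains to prove Theorem~\ref{thmDensity}. This problem is not
conformally invariant, and cubes replace the sphere as the model. Write
$v=\Vol(M,g)$.

\subsection{The model on cubes}
For an open cube $Q\subset\R^n$ and $V\in C_c^\infty(Q)$, let $N_Q(V)$
be the index of $\int_Q(|\nabla u|^2-Vu^2)\,dx$ on
$C^\infty(\overline Q)$. Define $b_n$ as the least constant such that
\begin{gather}\label{defb}
  \int_QV\,dx\leq b_nN_Q(V)^{2/n}|Q|^{1-2/n}
\end{gather}
for all $V$. By scaling, it does not depend on $Q$. Identifying opposite
faces of $Q$ does not increase the index. Hence $b_n$ is finite, by
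Lemma~\ref{lemRenorm}\,a) and~\eqref{korevaar} on the flat torus. It is
clearly positive.

For $K>1$, a \emph{$K$-chart} is a chart of $M$ in which the ratios
$dg/dx$ and $|\xi|_g^2\,dg/(|\xi|^2dx)$ lie in $[K^{-1},K]$. Given a
finite measure on $M$, there are finitely many disjoint open sets, each
contained in a $K$-chart, whose union has full measure. To find them,
cover $M$ by finitely many small balls whose boundaries have measure
zero, and remove from each ball the closures of the preceding ones.

\subsection{Test potentials}
\begin{lemma}\label{lemDensLower}
  We have $\liminf_{k\to\infty}\kappa_k(g)k^{-2/n}\geq b_nv^{1-2/n}$.
\end{lemma}
\begin{proof}
  Fix $K>1$. Choose $V$ on the unit cube $Q$ with $j=N_Q(V)\geq1$ and
  $\int_Q V\,dx\geq K^{-1}b_nj^{2/n}$. For large $k$, put
  $z=\lfloor k/j\rfloor$ and define $t$ by $zt^n=K^{-2}v$. The disjoint
  open sets described above, for the measure $dg$, have total Euclidean
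  volume at least $K^{-1}v$. Since $t\to0$, they contain $z$ disjoint
  closed coordinate cubes $\overline{Q_i}$ of side $t$ when $k$ is
  large.

  Let $V_i$ be the translate of $t^{-2}V(\cdot/t)$ to $Q_i$. Define $W$
  by $W\,dg=K^{-1}V_i\,dx$ on $Q_i$, and $W=0$ elsewhere. Then
  $$\int_M(|\nabla u|_g^2-Wu^2)\,dg\geq
  K^{-1}\sum_i\int_{Q_i}(|\nabla u|^2-V_iu^2)\,dx,$$
  so $N(g,W)\leq zj\leq k$. By Lemma~\ref{lemRenorm}\,b),
  $$\kappa_k(g)\geq K^{-1}zt^{n-2}\int_Q V\,dx
  \geq K^{-4}b_n(zj)^{2/n}v^{1-2/n}.$$
  Let $k\to\infty$ and then $K\to1$.
\end{proof}

\subsection{Limit measures}
Let $\rho_k\geq0$ be smooth with $N(g,\rho_k)\leq k$. By
Lemma~\ref{lemRenorm}\,b), \eqref{kappanu} and~\eqref{korevaar}, the
measures $k^{-2/n}\rho_k\,dg$ have bounded mass.
\begin{lemma}\label{lemDensUpper}
  If $\sigma$ is the weak limit of a subsequence of these measures, then
  for each continuous $\varphi\geq0$,
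  $$\int_M\varphi\,d\sigma\leq b_n\|\varphi\|_{L^{n/(n-2)}(dg)}.$$
\end{lemma}
\begin{proof}
  Let $Q_i$ be finitely many disjoint open coordinate cubes in
  $K$-charts, and fix $\alpha_i\in C_c^\infty(Q_i)$. The numbers
  $k_i=N(Q_i,g,\rho_k)$ satisfy $\sum_ik_i\leq k$. Define $V_i$ by
  $$V_i\,dx=K^{-1}\bigl(\rho_k\sin^2\alpha_i
  -|\nabla\alpha_i|_g^2\bigr)dg.$$
  By~\eqref{cutoff} and~\eqref{indexsum}, $N_{Q_i}(V_i)\leq k_i$.
  Inequality~\eqref{defb} gives
  $$\int_M\rho_k\sin^2\alpha_i\,dg\leq
  K^2b_nk_i^{2/n}\Vol(Q_i,g)^{1-2/n}+\int_M|\nabla\alpha_i|_g^2\,dg.$$
  The last term does not depend on $k$. Multiply by
  $k^{-2/n}\varphi_i$, where $\varphi_i=\inf_{Q_i}\varphi$, sum over $i$
  and apply H\"older's inequality. Pass to the limit in $k$, and then
  let $\sin^2\alpha_i$ increase to $\mathbf{1}_{Q_i}$. We obtain
  $$\sum_i\varphi_i\,\sigma(Q_i)\leq
  K^2b_n\|\varphi\|_{L^{n/(n-2)}(dg)}.$$

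  Now take disjoint open sets in $K$-charts whose union has full
  $\sigma$-measure. In each chart take a fine cubical grid, translated
  so that its hyperplanes are $\sigma$-null. Let the $Q_i$ be the grid
  cubes contained in these open sets. As the mesh tends to zero, the
  left side tends to $\int_M\varphi\,d\sigma$. Finally, let $K\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDensity}]
  Choose densities with $\lambda_k(g,\rho_k)=1$ and
  $\int_M\rho_k\,dg\geq\kappa_k(g)-1$. Lemma~\ref{lemDensUpper} with
  $\varphi=1$ shows that
  $$\limsup_{k\to\infty}\kappa_k(g)k^{-2/n}\leq b_nv^{1-2/n}.$$
  Together with Lemma~\ref{lemDensLower}, this proves the Weyl law.

  Now let $(\rho_k)$ be any sequence as in the theorem, and let $\sigma$
  be a limit measure. Then $\sigma(M)=b_nv^{1-2/n}$, so equality holds
  in Lemma~\ref{lemDensUpper} for $\varphi=1$. Apply the lemma to
  $\varphi=1+t\psi$, with $\psi$ continuous and $t$ small of either
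  sign. The derivatives of the two sides at $t=0$ must agree:
  $$\int_M\psi\,d\sigma=b_nv^{-2/n}\int_M\psi\,dg.$$
  Every limit measure therefore equals $b_nv^{-2/n}dg$, which proves the
  weak convergence.
\end{proof}

\end{document}
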